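\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
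\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}

\title[Switches, thin groups, free groups]{From switches to thin groups and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that no algorithm can distinguish the generating pairs of $\SL_N(\Z)$ from the pairs that generate a free group, for a certain fixed $N$. This remains true for pairs that generate every finite quotient of $\SL_N(\Z)$.
With a larger, fixed number of generators the same holds in $\SL_n(\Z)$ and $\Sp_{2n}(\Z)$ for all $n \geq 10$. For $n \geq 6$ it is undecidable whether a Zariski dense subgroup of one of these groups is thin, and whether finitely many rational matrices generate a discrete subgroup of $\SL_n(\R)$.
The proofs rest on the notion of a switch, which converts a single instance of a membership problem into the collapse of a free product onto the ambient group.
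\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is a device for building matrix groups, which we call a \emph{switch}. It consists of groups $L \leq D \leq \SL_n(\Z)$ and elements $h_1,h_2,\ldots \in D$ for which membership in $L$ is undecidable, together with a matrix coefficient that is large on all non-trivial elements of $D$. If a suitable finitely generated group $\Lambda$ contains a switch, then we can write down subgroups
\[
\Gamma_m = \langle L,\ h_my,\ t_1,\ldots,t_l \rangle \leq \Lambda
\]
in which only one generator depends on $m$. When $h_m \notin L$, the group $\Gamma_m$ is the free product of $L$ and a free group. When $h_m \in L$, it is all of $\Lambda$. Since $L$ can be chosen to be free, we obtain an analogue, inside one arithmetic group, of the theorem of Adian and Rabin \cite{Rabin} on properties of finitely presented groups. We now describe the consequences.

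\subsection*{Application 1: what finite quotients cannot see}
How much do finite quotients tell us about a finitely generated, residually finite group? Surveys of this question can be found in \cite{BridsonSurvey,KammeyerKionke}. Kionke and Schesler \cite{KionkeSchesler} showed that very little may be visible: they constructed a $2$-generated amenable subgroup of a group with property $(\tau)$ such that the inclusion induces an isomorphism of profinite completions. Their groups are assembled for this purpose inside products of alternating groups. We study the algorithmic side of the question for subgroups of a classical group.

Call a subgroup $\Gamma \leq \Lambda$ \emph{profinitely dense} if it maps onto every finite quotient of $\Lambda$. Margulis and Soifer \cite{MargulisSoifer} discovered that $\SL_n(\Z)$, $n \geq 3$, has proper profinitely dense subgroups, and finitely generated free examples were given by Soifer and Venkataramana \cite{SoiferVenkataramana}. So the congruence images of a set of matrices do not reveal whether it generates $\SL_n(\Z)$. Our main result says that no algorithm does, even for two matrices.

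\begin{theorem}[Theorem~\ref{thm:two}]\label{thm:two-intro}
There are an integer $N$, a matrix $a \in \SL_N(\Z)$ and a computable sequence $(b_m)_{m \in \N}$ in $\SL_N(\Z)$ such that
\begin{enumerate}
\item every group $\langle a,b_m \rangle$ is profinitely dense in $\SL_N(\Z)$,
\item every group $\langle a,b_m \rangle$ is either equal to $\SL_N(\Z)$ or free of rank $2$,
\item there is no algorithm that decides, given $m$, which of the two cases occurs.
\end{enumerate}
\end{theorem}

Hence every property that separates $\SL_N(\Z)$ from its free subgroups is undecidable for pairs of integral matrices. This includes property $(\mathrm{T})$, property $(\tau)$, the congruence subgroup property, hyperbolicity and torsion-freeness. It is also undecidable whether the surjection $\widehat{\langle a,b_m\rangle} \to \widehat{\SL_N(\Z)}$ is an isomorphism. Earlier undecidability results on profinite completions, due to Bridson \cite{BridsonDecision} and to Bridson and Wilton \cite{BridsonWilton}, concern specially constructed groups.

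\subsection*{Application 2: thin groups}
A Zariski dense subgroup of infinite index in an arithmetic group is called \emph{thin}. Such groups occur as monodromy groups and in Diophantine problems, and proving or disproving thinness is often the main difficulty in a given example; see \cite{Sarnak,KLLR}. The Zariski density of a finitely generated subgroup of $\SL_n(\Z)$ can be tested, and its congruence images can be computed \cite{DFH}. Whether thinness can be tested is a basic problem of the subject; see \cite{DetinkoFlannery,Problems}.

Mihailova \cite{Mihailova} proved that the membership problem is unsolvable in a direct product of two free groups, and thus in $\SL_4(\Z)$. Miller \cite{Miller} deduced that the generation problem is unsolvable in such products. Unlike the former, the latter statement does not pass to overgroups: the subgroups involved lie in $\SL_2 \times \SL_2$ and are far from being Zariski dense in $\SL_4$. To our knowledge the following is the first result of this kind for lattices in simple Lie groups.

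\begin{theorem}[Theorem~\ref{thm:arithmetic}]\label{thm:thin-intro}
Let $n \geq 6$ and let $\Lambda$ be $\SL_n(\Z)$ or $\Sp_{2n}(\Z)$. There is a $k \in \N$ for which no algorithm decides whether $k$ given matrices generate $\Lambda$ or a thin subgroup, even if it is known that one of the two holds and that the subgroup is profinitely dense.
\end{theorem}

It follows that the generation problem is unsolvable in $\Aut(F_n)$ and $\Out(F_n)$ for $n \geq 6$, and in the mapping class groups of closed surfaces of genus at least $6$; see Corollary~\ref{cor:mcg}.

\subsection*{Application 3: free groups}
The \emph{freeness problem} asks whether given matrices freely generate a free group; see again \cite{DetinkoFlannery,Problems}. Its analogue for semigroups was shown to be undecidable by Klarner, Birget and Satterfield \cite{KBS}. Mihailova's groups are of no help for the group version, because they contain $\Z^2$. Theorem~\ref{thm:two-intro} settles the problem for two generators in a large dimension. If we allow more generators, dimension $10$ is enough.

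\begin{theorem}[Theorem~\ref{thm:arithmetic}]\label{thm:free-intro}
For $n \geq 10$, the thin subgroups in Theorem~\ref{thm:thin-intro} can be taken to be free of rank $k$. In particular, the freeness problem is unsolvable in $\SL_n(\Z)$ and in $\Sp_{2n}(\Z)$.
\end{theorem}

The key step is the construction of a finitely generated \emph{free} subgroup of $\SL_{10}(\Z)$ with unsolvable membership problem (Proposition~\ref{prop:ten}). For this we let a queue machine run inside a free group. The cancellation argument behind this goes back to Goldstein and Turner \cite{GoldsteinTurner}. As far as we know, the idea of combining it with tag systems is due to Carvalho \cite{Carvalho}, who applied it to the Post correspondence problem for free groups. We prove the version that we need from scratch.

\subsection*{Application 4: discrete groups}
Kapovich \cite{Kapovich} proved that discreteness of subgroups of $\SL_2(\mathbb{C})$ is undecidable for machines that compute with real numbers. His argument exploits the fractal boundary of a space of representations and does not apply to rational input and ordinary algorithms. Our method does.

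\begin{theorem}[Corollary~\ref{cor:discrete}]\label{thm:discrete-intro}
Let $n \geq 6$. No algorithm decides whether finitely many matrices in $\SL_n(\Q)$ generate a discrete or a dense subgroup of $\SL_n(\R)$, even if it is known that one of the two holds.
\end{theorem}

\subsection*{Organization of the article}
Switches are defined in Section~\ref{sec:definitions}, where we also turn Mihailova's group into a switch of dimension $6$. A free switch of dimension $10$ is built in Section~\ref{sec:free}. Section~\ref{sec:groups} contains the construction of the groups $\Gamma_m$ and the proof of the dichotomy. Theorems~\ref{thm:thin-intro}, \ref{thm:free-intro} and \ref{thm:discrete-intro} are deduced in Section~\ref{sec:decision}. In Section~\ref{sec:two} we reduce the number of generators to two, and Section~\ref{sec:questions} lists some cases that our method leaves open.

\section{Definitions and Examples}\label{sec:definitions}
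\subsection{Notation}
For a vector $v$ and a linear form $f$, the map $x \mapsto f(x)v$ is denoted by $v \otimes f$. All real vector spaces are finite-dimensional and carry a Euclidean norm $|\cdot|$, and $\|\cdot\|$ is the operator norm. For $g \in \SL_2(\Z)$ we put $\nu(g) = \tr(gg^T)$. This is the sum of the squares of the entries, so $\nu(g) = \nu(g^{-1}) \geq 2$.

Let $S \cong \Z^3$ be the lattice of symmetric integral $2 \times 2$ matrices. An element $g \in \SL_2(\Z)$ acts on $S$ by $\bar{g}(Y) = gYg^T$. We have $\det \bar{g} = 1$, $\tr \bar{g} = (\tr g)^2 - 1$ and $\|\bar{g}\| \leq C\nu(g)$ for a constant $C$.

\subsection{Definition of switches}
\begin{definition}\label{def:switch}
A \emph{switch} $\cS = (D,L,(h_m)_{m\in\N},u,\phi)$ of dimension $n$ consists of a group $D \leq \SL_n(\Z)$, a finitely generated subgroup $L \leq D$, a computable sequence $(h_m)$ in $D$, a vector $u \in \Z^n$ and a linear form $\phi \colon \Z^n \to \Z$ with $\phi(u) = 0$, subject to the following conditions.
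\begin{enumerate}[label=(S\arabic*)]
\item\label{it:undec} The set $I_\cS = \{m \in \N \mid h_m \in L\}$ is undecidable.
\item\label{it:large} There is a $\delta > 0$ such that $\phi(du) \geq \delta \max(\|d\|,\|d^{-1}\|)$ for all $d \in D \setminus \{1\}$.
\end{enumerate}
We call $\cS$ \emph{free} if $L$ is a free group. We say that $\cS$ \emph{lies in} a group $\Lambda_0$ if $D \leq \Lambda_0$.
\end{definition}

By adding coordinates on which $D$ acts trivially, we can regard a switch of dimension $n$ as a switch of any larger dimension.

Condition \ref{it:large} is what allows $D$ to be a free factor of a larger discrete group, although $D$ contains $\Z^2$. That positivity can be used in this way is an insight of Danciger, Gu\'eritaud and Kassel \cite{DGK}.

\subsection{A switch of dimension $6$}
Both of our examples start from Schottky groups.

\begin{lemma}\label{lem:schottky}
Let $k \in \N$. Every finite index subgroup of $\SL_2(\Z)$ contains a free group $F$ of rank $k$ such that, for some $C > 0$ and all $g = (g_{ij}) \in F \setminus \{1\}$,
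\[
|\tr g| \geq 3 \quad\text{ and }\quad \nu(g) \leq C g_{21}^2.
\]
\end{lemma}
\begin{proof}
Pick two hyperbolic elements of the subgroup with four distinct fixed points in $\R \cup \{\infty\}$. These points are irrational, so suitable powers generate a Schottky group whose four defining intervals are bounded subsets of $\R$. Let $F$ be a subgroup of rank $k$ of this group. Every $g \neq 1$ in $F$ is hyperbolic, and the points $g(\infty) = g_{11}/g_{21}$ and $g^{-1}(\infty) = -g_{22}/g_{21}$ lie in the four intervals. This bounds $g_{11}$ and $g_{22}$ by a multiple of $|g_{21}|$. As $|g_{21}| \geq 1$, the same follows for $g_{12} = (g_{11}g_{22}-1)/g_{21}$.
\end{proof}

\begin{proposition}\label{prop:six}
If $n \geq 6$, then there is a switch in every finite index subgroup of $\SL_n(\Z)$.
\end{proposition}
\begin{proof}
We may assume $n = 6$. Let $Q$ be a finitely presented group with unsolvable word problem, and let $F$ be a group as in Lemma~\ref{lem:schottky} that maps onto $Q$. Let $D = F \times F$ act on $S \oplus S$ by $\bar{g} \oplus \bar{g}'$. By the lemma we can arrange that $D$ lies in the given finite index subgroup. Following Mihailova \cite{Mihailova}, let $L$ consist of the pairs whose two entries have the same image in $Q$. It is generated by the diagonal and the pairs $(r,1)$, where $r$ runs through finitely many defining relators. If $(w_m)$ is a computable enumeration of $F$, then the elements $h_m = (w_m,1)$ satisfy \ref{it:undec}.

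Put $u = (E_{11},E_{11})$, where $E_{11}$ is the first matrix unit, and $\phi(Y,Y') = Y_{22} + Y'_{22}$. Then $\phi((g,g')u) = g_{21}^2 + (g'_{21})^2$. So $\phi(u) = 0$, and \ref{it:large} follows from Lemma~\ref{lem:schottky}.
\end{proof}

\section{A free switch}\label{sec:free}
\subsection{A queue machine in a free group}
A \emph{FRACTRAN program} is a finite list of positive rational numbers. One step replaces a positive integer $m$ by $fm$, where $f$ is the first entry of the list with $fm \in \Z$. The program halts if there is no such entry. By a theorem of Conway \cite{Conway}, there is a program for which the set $I \subseteq \N$ of inputs leading to a halt is undecidable. We fix such a program.

For a group $F$, we let $F \times F$ act on the set $F$ by $(g,g') \cdot w = gwg'^{-1}$.

\begin{proposition}\label{prop:queue}
There are a free group $F$ of finite rank, a finitely generated free subgroup $K \leq F \times F$ and a computable sequence $(w_m)$ in $F$ such that
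\begin{enumerate}
\item the stabilizer of the point $1 \in F$ in $K$ is trivial,
\item $w_m$ lies in the orbit $K \cdot 1$ if and only if $m \in I$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $p \geq 2$ be a common denominator of the entries of the program. For $0 \leq r < p$ let $f_r$ be the entry that is applied to the integers $m \equiv r \bmod p$, and put $f_r = 0$ if the program halts on these integers. Both $pf_r$ and $rf_r$ are integers.

Let $F$ be free on the letters $\mathsf{x},\mathsf{y},\mathsf{e},\mathsf{e}_0,\ldots,\mathsf{e}_{p-1}$ and put $w_m = \mathsf{x}^m\mathsf{e}$. We define a directed graph $\Theta$ with vertices $0,\ldots,p-1$. Every edge has an input letter and an output word, as in the following table, where $r$ runs through all vertices that satisfy the condition.
\[
\begin{array}{c|c|c|c}
\text{edge} & \text{input} & \text{output} & \text{condition}\\ \hline
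r \to r+1 & \mathsf{x} & 1 & r < p-1\\
r \to 0 & \mathsf{x} & \mathsf{y} & r = p-1\\
r \to r & \mathsf{e} & \mathsf{e}_r & \\
r \to r & \mathsf{y} & \mathsf{x}^{pf_r} & \\
r \to 0 & \mathsf{e}_r & \mathsf{x}^{rf_r}\mathsf{e} & f_r \neq 0\\
r \to 0 & \mathsf{e}_r & 1 & f_r = 0
\end{array}
\]
An edge traversed backwards has the inverse input and output. Multiplying along an edge path $\gamma$, we obtain its input $\iota(\gamma) \in F$ and its output $\theta(\gamma) \in F$. The table has two features:
\begin{enumerate}[label=(\alph*)]
\item at each vertex, at most one edge with a given input starts and at most one ends;
\item the input letter of an edge does not occur in its output.
\end{enumerate}
By (a), a reduced path spells a reduced input word. Hence the homomorphism $(\iota,\theta) \colon \pi_1(\Theta,0) \to F \times F$ is injective. Let $K$ be its image.

We read $\Theta$ as a machine. Given a vertex and a non-empty reduced word, it follows the edge whose input is the first letter of the word (if there is one), deletes this letter, and multiplies by the output on the right. If $m = jp + r$ and the machine starts in $(0,w_m)$, then it passes through $(r,\mathsf{y}^j\mathsf{e}_r)$. From there it reaches $(0,w_{f_rm})$ if $f_r \neq 0$, and $(0,1)$ if $f_r = 0$. At all intermediate stages the word is non-empty. So the machine reaches $(0,1)$ exactly if $m \in I$. In this case it has traced a loop $\gamma$ with $\iota(\gamma)^{-1}w_m\theta(\gamma) = 1$, which means that $w_m \in K \cdot 1$.

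Conversely, let $w \in F$ and let $\gamma = \gamma_1 \cdots \gamma_k$ be a reduced loop at $0$ with $\iota(\gamma)^{-1}w\theta(\gamma) = 1$. Write $c_i = \iota(\gamma_i)$ and define $z_0 = w$ and $z_i = c_i^{-1}z_{i-1}\theta(\gamma_i)$, so that $z_k = 1$. Suppose that, for some $i$, the reduced word $z_{i-1}$ does not begin with $c_i$. Then $c_i^{-1}z_{i-1}$ is reduced, and by (b) its first letter is not cancelled by $\theta(\gamma_i)$. Thus $z_i$ begins with $c_i^{-1}$, which is different from $c_{i+1}$ if $i<k$. By induction $z_k$ begins with $c_k^{-1}$, a contradiction.

Therefore every $z_{i-1}$ begins with $c_i$, that is, $\gamma$ is the run of the machine on $(0,w)$. For $w = 1$ this forces $k = 0$ and proves (1). For $w = w_m$ it shows $m \in I$ and completes the proof of (2).
\end{proof}

\subsection{Reflections}
A pair $(v,f)$ with $f(v) = -2$ defines a reflection $1 + v \otimes f$. The following lemma is a special case of the theory of Tits and Vinberg \cite{Vinberg}. The vectors $v_i$ need not be linearly independent, and there may be infinitely many of them.

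\begin{lemma}\label{lem:reflections}
Let $(v_i,f_i)_{i \in J}$ satisfy $f_i(v_i) = -2$ and $f_i(v_j) \geq 2$ for $i \neq j$, and put $r_i = 1 + v_i \otimes f_i$. Let $w = r_{i_k} \cdots r_{i_1}$, where $k \geq 1$ and $i_j \neq i_{j+1}$ for all $j$. If $x$ is a vector with $f_{i_j}(x) > 0$ for all $j$, then
\[
wx = x + \sum_{j=1}^k \lambda_jv_{i_j} \quad\text{with}\quad f_{i_1}(x) = \lambda_1 \leq \dots \leq \lambda_k = -f_{i_k}(wx).
\]
\end{lemma}
\begin{proof}
Put $x_0 = x$, $\lambda_j = f_{i_j}(x_{j-1})$ and $x_j = r_{i_j}x_{j-1} = x_{j-1} + \lambda_jv_{i_j}$. Then $f_{i_j}(x_j) = -\lambda_j$, and therefore $\lambda_{j+1} - \lambda_j = (f_{i_j} + f_{i_{j+1}})(x_j)$. The form $f_{i_j} + f_{i_{j+1}}$ is positive on $x$ and non-negative on every $v_i$. So if $\lambda_1,\ldots,\lambda_j$ are positive, then $\lambda_{j+1} > \lambda_j$.
\end{proof}

\subsection{A switch of dimension $10$}
We now attach a reflection to each point of $F$. This turns the orbit problem of Proposition~\ref{prop:queue} into a membership problem.

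\begin{proposition}\label{prop:ten}
If $n \geq 10$, then there is a free switch in every finite index subgroup of $\SL_n(\Z)$.
\end{proposition}
\begin{proof}
We may assume that $n = 10$ and that the given subgroup $\Lambda_0$ is normal in $\GL_{10}(\Z)$. Identify $\Z^{10}$ with $\End(S) \oplus \Z$. Realize the group $F$ of Proposition~\ref{prop:queue} as in Lemma~\ref{lem:schottky}, and let $H = F \times F$ act by
\[
(g,g')(X,t) = (\bar{g}X\bar{g}'^{-1},t).
\]
We can choose $F$ such that $H$ acts by elements of $\Lambda_0$. For $g \in F$ define
\[
v_g = (\bar{g},1), \qquad f_g(X,t) = \tr(\bar{g}^{-1}X) - 5t, \qquad r_g = 1 + v_g \otimes f_g.
\]
Then $f_g(v_{g'}) = (\tr g^{-1}g')^2 - 6$, which is $-2$ for $g = g'$ and at least $3$ otherwise. For $h \in H$ we have $hv_g = v_{h \cdot g}$ and $f_g \circ h^{-1} = f_{h \cdot g}$. Hence we obtain an action of $\cW \rtimes H$ on $\Z^{10}$, where $\cW$ is the abstract free product of groups $\langle r_g \rangle$ of order two, indexed by $g \in F$.

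This action preserves the non-degenerate symmetric form $\tr(X^*X') - 5tt'$, where $X^*$ is the adjoint of $X$ with respect to the quadratic form $\det$ on $S$. Indeed, $\bar{g}^* = \bar{g}^{-1}$, and $f_g$ is the pairing with $v_g$. Consequently $\|d^{-1}\|/\|d\|$ is bounded for $d \in \cW \rtimes H$.

Let $\mathbf{1} \in S$ be the identity matrix and let $P \in \End(S)$ be the map $Y \mapsto \tr(Y)\mathbf{1}$. We put
\[
u = (P,-1) \quad\text{ and }\quad \phi(X,t) = \tr(X(\mathbf{1})) + 4t.
\]
A direct calculation gives
\begin{equation}\label{eq:pairings}
f_g(u) = \nu(g) + 5, \qquad \phi(v_g) = \nu(g) + 4, \qquad \phi((g,g')u) = \nu(g)\nu(g') - 4.
\end{equation}
In particular $\phi(u) = 0$. If $(g,g') \neq 1$, then $\nu(g)\nu(g') \geq 6$, so that $\phi((g,g')u) \geq \frac13\nu(g)\nu(g')$.

The norms of $v_g$ and $f_g$ are bounded by a constant multiple of $\nu(g)$, and $\|(g,g')\|$ is bounded by a constant multiple of $\nu(g)\nu(g')$. By \eqref{eq:pairings} there is thus a $\rho > 0$ such that all real vectors $x$ with $|x - u| \leq \rho$ satisfy
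\[
|\phi(x)| \leq 1, \qquad f_g(x) \geq 1 \ \text{ for } g \in F, \qquad \phi((g,g')x) \geq \tfrac16\nu(g)\nu(g') \ \text{ for } (g,g') \neq 1.
\]
For the same reason there is an $\epsilon > 0$ such that the convex cone $\mathcal{C} = \{z \mid \phi(z) \geq \epsilon|z|\}$ contains all vectors $v_g$, $x + v_g$ and $hx$, where $g \in F$, $h \in H \setminus \{1\}$ and $|x-u| \leq \rho$.

Now let $d = wh \neq 1$ with $w \in \cW$ and $h \in H$, and let $|x - u| \leq \rho$. We have $f_g(hx) \geq 1$ for all $g$. By Lemma~\ref{lem:reflections}, $dx = hx + \sum_j \lambda_jv_{g_j}$ with all $\lambda_j \geq 1$, and the sum is non-empty if $h = 1$. Hence $dx \in \mathcal{C}$. For $|\xi| \leq \rho$ we deduce
\[
2\phi(du) = \phi(d(u+\xi)) + \phi(d(u-\xi)) \geq \epsilon|d(u+\xi)| + \epsilon|d(u-\xi)| \geq 2\epsilon|d\xi|,
\]
and so $\phi(du) \geq \epsilon\rho\|d\|$. It follows that $\cW \rtimes H$ acts faithfully and that its subgroups satisfy \ref{it:large}.

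Write $r = r_1$ and put $D = \langle H, rHr \rangle \leq \Lambda_0$ and $L = \langle K, rKr \rangle$. Let $\cW_K \leq \cW$ be generated by the $r_g$ with $g \in K \cdot 1$. Since $K$ acts freely and transitively on this orbit,
\[
\langle K,r \rangle = \cW_K \rtimes K \cong K \ast \langle r \rangle.
\]
Therefore $L \cong K \ast K$ is free of finite rank. Finally, let
\[
h_m = r_{w_m}r = (w_m,1) \cdot r(w_m,1)^{-1}r \in D.
\]
If $w_m = k \cdot 1$ for some $k \in K$, then $h_m = k \cdot rk^{-1}r \in L$. Otherwise $h_m$ lies in $\cW \setminus \cW_K$ and hence not in $L$. So $h_m \in L$ if and only if $m \in I$, which is \ref{it:undec}.
\end{proof}

\section{The groups of a switch}\label{sec:groups}
\subsection{Alternating words}
Let $y$ be an element and $\cA$ a subset of a group. An \emph{alternating word} is a non-empty product in which letters from $\cA$ alternate with powers $y^j$, $j \neq 0$. The next lemma is a form of the usual ping-pong lemma. Unipotent players are used in a similar way in \cite{GelanderMeiri}.

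\begin{lemma}\label{lem:pingpong}
Let $V$ be a real vector space and let $U \in V$ and $\Phi \in V^*$ be non-zero with $\Phi(U) = 0$. Let $\cA \subseteq \GL(V)$ and $\delta > 0$ satisfy $|\Phi(aU)| \geq \delta\|a\|$ for all $a \in \cA$. Let $y_0 \in \GL(V)$ and $\kappa \in \N$ be such that $j^{-\kappa}y_0^j$ converges to a positive multiple of $U \otimes \Phi$ as $|j| \to \infty$. Then some positive power $y$ of $y_0$ has the following properties.
\begin{enumerate}
\item There is a neighbourhood of $1$ in $\GL(V)$ that contains no alternating word.
\item Suppose that $\kappa$ is even, that $y_0$ fixes $U$ and $\Phi$, and that $\Phi(aU) > 0$ for all $a \in \cA$. Then $\Phi(\gamma U) > 0$ for every alternating word $\gamma$ that has a letter from $\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\delta \leq |\Phi|\,|U|$. Put $\eta = \delta/(2|U|+2)$ and
\[
\mathcal{M} = \{x \neq 0 \mid |\Phi(x)| \geq \eta|x|\} \neq \emptyset.
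\]
Choose $\epsilon \in (0,1]$ so small that $\epsilon|\Phi| \leq \delta/2$ and that the closed ball $B$ of radius $\epsilon$ around $U$ misses $\mathcal{M} \cup \{0\}$. Let $\mathcal{N} = \R^\times B$. For $x \in B$ and $a \in \cA$ we have $|\Phi(ax)| \geq \frac{\delta}{2}\|a\| \geq \eta|ax|$, so $a\mathcal{N} \subseteq \mathcal{M}$. As $\mathcal{M}$ is projectively compact, $y_0^j\mathcal{M} \subseteq \mathcal{N}$ for all large $|j|$. Choose $y$ such that $y^j\mathcal{M} \subseteq \mathcal{N}$ for all $j \neq 0$.

Fix $x \in \mathcal{M}$ and let $\gamma$ be an alternating word. For some $i \in \{1,2,3\}$, the element $y^i\gamma y^{-i}$ is an alternating word that begins and ends with a power of $y$. Hence $y^i\gamma y^{-i}x \in \mathcal{N}$. For each $i$, this condition on $\gamma$ defines a closed subset of $\GL(V)$ that does not contain $1$. This proves (1).

Under the assumptions of (2), the same inclusions hold for $\mathcal{N}^+ = \R_{>0}B$ and $\mathcal{M}^+ = \mathcal{M} \cap \{\Phi > 0\}$, after possibly replacing $y$ by a power. Deleting powers of $y$ at the two ends of $\gamma$ does not change $\Phi(\gamma U)$, and afterwards $\gamma U \in \mathcal{M}^+$.
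\end{proof}

The second lemma is purely combinatorial.

\begin{lemma}\label{lem:normalform}
Let $L \leq D$ be subgroups of a group $G$, let $h \in D \setminus L$, and let $y,s_1,\ldots,s_l \in G$, where $l \geq 1$ and repetitions are allowed. Put $\cA = (D \setminus \{1\}) \cup \{s_1^{\pm1},\ldots,s_l^{\pm1}\}$. Let $\alpha_1,\beta_1,\ldots,\alpha_l,\beta_l \geq 2$ be pairwise distinct integers with maximum $M$, and put
\[
t_0 = hy \quad\text{ and }\quad t_i = y^{\alpha_i}s_iy^{-\beta_i} \ \text{ for } 1 \leq i \leq l.
\]
Then every non-trivial element of the abstract free product $L \ast F(t_0,\ldots,t_l)$ is mapped to an alternating word in $G$ that has a letter from $\cA$. If this word begins or ends with $y^j$, then $|j| \leq M$.
\end{lemma}
\begin{proof}
Consider first a non-trivial element $w$ of $L \ast \langle t_0 \rangle$ in normal form, and substitute $hy$ for $t_0$. Between two consecutive letters $y^{\pm1}$ we find an element
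\[
\gamma h, \qquad h^{-1}\gamma, \qquad \gamma \quad\text{ or }\quad h^{-1}\gamma h,
\]
where $\gamma \in L$, and $\gamma \neq 1$ in the last two cases. None of these is trivial, because $h \notin L$. If $t_0^{\pm1}$ occurs only once, then one of the first two expressions stands next to $y^{\pm1}$. So $w$ gives an alternating word that has a letter from $D \setminus \{1\}$ and in which all exponents of $y$ are $\pm1$.

A general element is a product $w_0\tau_1w_1 \cdots \tau_kw_k$, where $w_j \in L \ast \langle t_0 \rangle$ and $\tau_j \in \{t_1^{\pm1},\ldots,t_l^{\pm1}\}$, and where $\tau_{j+1} \neq \tau_j^{-1}$ if $w_j = 1$. After substitution, two consecutive letters $s_i^{\pm1}$ are separated by $y^{-\mu}w_jy^{\mu'}$, where $\mu,\mu'$ are among the $\alpha_i,\beta_i$. If $w_j = 1$, then $\mu \neq \mu'$. If $w_j \neq 1$, then $y^{-\mu}w_jy^{\mu'}$ is an alternating word that begins and ends with a power of $y$, since $\mu,\mu' \geq 2$. The same considerations apply to the pieces $w_0y^{\mu'}$ and $y^{-\mu}w_k$ at the two ends, and they give the bound on the outer exponents.
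\end{proof}

\subsection{The dichotomy}
We call a non-trivial representation of $\SL_n(\R)$ \emph{elementary} if it is a direct sum of copies of the standard representation, its dual and the trivial representation. Such a representation is faithful, and we use it to identify $\SL_n(\R)$ with its image.

\begin{theorem}\label{thm:dichotomy}
Let $\SL_n(\R) \leq \GL_N(\R)$ be an elementary representation. Let $\Lambda \leq \GL_N(\R)$ be a finitely generated group that contains a finite index subgroup $\Lambda_0$ of $\SL_n(\Z)$. Assume that $\Lambda$ is connected in the Zariski topology, or that $N=n$ and $\Lambda = \GL_n(\Z)$. Let $\cS = (D,L,(h_m),u,\phi)$ be a switch in $\Lambda_0$. Then there are $y,t_1,\ldots,t_l \in \Lambda$ such that the groups
\[
\Gamma_m = \langle L,\ h_my,\ t_1,\ldots,t_l \rangle
\]
have the following properties.
\begin{enumerate}
\item If $m \in I_\cS$, then $\Gamma_m = \Lambda$.
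\item If $m \notin I_\cS$, then $\Gamma_m$ is the free product of $L$ and the free group with basis $h_my,t_1,\ldots,t_l$. Moreover, it is discrete and has infinite index in $\Lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $y_0 \in \Lambda_0$ be a positive power of $1 + u \otimes \phi$. On $\R^N$ it acts as $1 + X$ with $X^2 = 0$. The rank of $X$ is $\kappa = \kappa_1 + \kappa_2$, where $\kappa_1$ and $\kappa_2$ are the numbers of standard and of dual summands. Let $V = \bigwedge^\kappa\R^N$. The operator $\bigwedge^\kappa X$ has rank one and square zero, so it equals $U \otimes \Phi$ with $\Phi(U) = 0$. On $V$ we have $j^{-\kappa}y_0^j \to U \otimes \Phi$ as $|j| \to \infty$.

Let $d \in D \setminus \{1\}$. The operator $Xd$ acts on the image of $X$ in a standard summand by $c\,\phi(du)$, and in a dual summand by $-c\,\phi(d^{-1}u)$, where $c>0$ is the exponent in the definition of $y_0$. The number $\Phi(dU)$ is the determinant of $Xd$ on the image of $X$. By \ref{it:large},
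\[
|\Phi(dU)| = c^\kappa\phi(du)^{\kappa_1}\phi(d^{-1}u)^{\kappa_2} \geq \delta^\kappa\max(\|d\|,\|d^{-1}\|)^\kappa,
\]
and the right hand side is at least a constant multiple of the norm of $d$ on $V$.

The set $\Omega = \{s \in \Lambda \mid \Phi(sU) \neq 0 \neq \Phi(s^{-1}U)\}$ is Zariski open, and it contains $D \setminus \{1\} \neq \emptyset$. If $\Lambda$ is connected, then $\Omega$ is dense in $\Lambda$. If $\Lambda = \GL_n(\Z)$, then $\Omega$ is dense as well, because $\phi(su)$ does not vanish identically on either of the two components. So for every $g \in \Lambda$ there is an $s \in \Omega$ with $gs \in \Omega$. It follows that $\Lambda$ has a finite generating set $s_1,\ldots,s_l$ contained in $\Omega$.

Thus Lemma~\ref{lem:pingpong} applies to the action of $\cA = (D \setminus \{1\}) \cup \{s_i^{\pm1}\}$ and $y_0$ on $V$, and provides a power $y$ of $y_0$. Put $t_i = y^{\alpha_i}s_iy^{-\beta_i}$ with exponents as in Lemma~\ref{lem:normalform}.

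If $h_m \in L$, then $\Gamma_m$ contains $y$ and therefore every $s_i$. This proves (1). If $h_m \notin L$, then Lemmas~\ref{lem:pingpong} and \ref{lem:normalform} show that the non-trivial elements of the abstract free product are mapped outside a fixed neighbourhood of $1$. So $\Gamma_m$ is this free product and is discrete. For $\gamma \in \Gamma_m \setminus \{1\}$ and $j \in \Z$, the element $\gamma y^j$ is again an alternating word. Hence $\Gamma_m \cap \langle y \rangle = 1$, and the index of $\Gamma_m$ is infinite.
\end{proof}

\begin{example}\label{ex:classical}
The assumptions on $\Lambda$ hold for the arithmetic subgroups of $\SL_n$, of $\Sp_{2n}$, and of $\SO(q)$ with $q$ of Witt index at least $n$, over any number field, for $n \geq 6$. To see this, restrict scalars to $\Q$. In the last two cases let $\SL_n$ act on a pair of dual isotropic subspaces of dimension $n$.
\end{example}

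\subsection{Profinite density}
In the proof of Theorem~\ref{thm:dichotomy} we are free to repeat the $s_i$ and to choose the exponents. We use this freedom as in \cite{MargulisSoifer,SoiferVenkataramana}. Let $\mathbf{G}$ be $\SL_n$ or $\Sp_{2n}$ with $n \geq 3$. We rely on two standard results. First, every finite index subgroup of $\mathbf{G}(\Z)$ contains a principal congruence subgroup \cite{BMS}. Second, a finitely generated Zariski dense subgroup of $\mathbf{G}(\Z)$ has open closure in $\mathbf{G}(\widehat{\Z})$ \cite{Weisfeiler}.

\begin{lemma}\label{lem:dense}
Let $s_1,\ldots,s_l$ generate $\mathbf{G}(\Z)$, put $s_{l+i} = s_i$ for $1\leq i\leq l$, and let $y \in \mathbf{G}(\Z)$. There are pairwise distinct integers $\alpha_i,\beta_i \geq 2$ such that the elements $t_i = y^{\alpha_i}s_iy^{-\beta_i}$, $1 \leq i \leq 2l$, generate a profinitely dense subgroup.
\end{lemma}
\begin{proof}
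The Frattini subgroup of the compact $2$-adic Lie group $\mathbf{G}(\Z_2)$ is open. So there is a power $q_0$ of $2$ such that every subset of $\mathbf{G}(\Z)$ that generates $\mathbf{G}(\Z/q_0)$ topologically generates $\mathbf{G}(\Z_2)$. For $i \leq l$ choose exponents that are divisible by the order of $y$ modulo $q_0$. Then $t_i \equiv s_i \bmod q_0$, and $\langle t_1,\ldots,t_l \rangle$ is Zariski dense. Its closure in $\mathbf{G}(\widehat{\Z})$ contains the principal congruence subgroup of some level $q$. For $i > l$ choose exponents that are divisible by the order of $y$ modulo $q$. Then $t_{l+1},\ldots,t_{2l}$ generate $\mathbf{G}(\Z/q)$, and the claim follows.
\end{proof}

\section{Decision problems}\label{sec:decision}
For a fixed group $\Lambda$, the generators of $L$ and the elements $y,t_1,\ldots,t_l$ of Theorem~\ref{thm:dichotomy} form a finite amount of data, and $h_m$ is computable. So a generating tuple of $\Gamma_m$ can be computed from $m$. An algorithm that tells the two cases of the theorem apart would decide $I_\cS$, contrary to \ref{it:undec}.

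\begin{theorem}\label{thm:arithmetic}
Let $n \geq 6$ and let $\Lambda$ be $\SL_n(\Z)$ or $\Sp_{2n}(\Z)$. There are an undecidable set $I \subseteq \N$, a number $k$ and a computable sequence of $k$-tuples in $\Lambda$ with the following properties. Every tuple generates a profinitely dense subgroup $\Gamma_m$. If $m \in I$, then $\Gamma_m = \Lambda$. If $m \notin I$, then $\Gamma_m$ is thin, and for $n \geq 10$ it is free of rank $k$.
\end{theorem}
\begin{proof}
Take a switch from Proposition~\ref{prop:six}, or from Proposition~\ref{prop:ten} if $n \geq 10$. In the latter case use a basis of $L$ as its generating set. Apply Theorem~\ref{thm:dichotomy}, with the elements $t_i$ chosen as in Lemma~\ref{lem:dense}. Profinitely dense subgroups are dense in $\mathbf{G}(\Z_2)$ and hence Zariski dense.
\end{proof}

\begin{corollary}\label{cor:discrete}
Let $n \geq 6$. There is a computable sequence of finite subsets of $\SL_n(\Z[\frac12])$, each of which generates a discrete or a dense subgroup of $\SL_n(\R)$, such that no algorithm decides which case occurs.
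\end{corollary}
\begin{proof}
The group $\Lambda = \SL_n(\Z[\frac12])$ is finitely generated and dense in $\SL_n(\R)$. Apply Proposition~\ref{prop:six} and Theorem~\ref{thm:dichotomy}.
\end{proof}

\begin{corollary}\label{cor:mcg}
Let $n \geq 6$ and let $G$ be $\Aut(F_n)$, $\Out(F_n)$ or the mapping class group of the closed orientable surface of genus $n$. No algorithm decides whether a given finite subset generates $G$, or whether it generates a subgroup of finite index.
\end{corollary}
\begin{proof}
The group $G$ maps onto $\Lambda = \GL_n(\Z)$ or $\Lambda = \Sp_{2n}(\Z)$, and the kernel is finitely generated by theorems of Magnus \cite{Magnus} and Johnson \cite{Johnson}. So we can compute finite generating sets for the preimages of the groups $\Gamma_m$ of Theorem~\ref{thm:dichotomy}.
\end{proof}

\section{Two generators}\label{sec:two}
We place a long tuple in the diagonal blocks of one matrix $g$ and let a second matrix $a$ rotate the blocks. Then we multiply $g$ by a reflection $z$ that commutes with $a$ and links the blocks. In the free case $z$ creates no relations, provided that a certain matrix coefficient is positive. Our first task is to secure this positivity.

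\subsection{A positive tuple}
Fix a free switch $\cS$ of dimension $10$. After rescaling and a change of basis we may assume that $u = e_1$ and $\phi = e_2^*$.

\begin{proposition}\label{prop:positive}
There are a prime $\ell \geq 5$, an element $y \in \SL_{10}(\Z)$ fixing $u$ and $\phi$, and elements $x_1,\ldots,x_\ell \in \SL_{10}(\Z)$, where $x_1$ depends computably on $m$ and the others do not depend on $m$, such that the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item\label{it:dense} The elements $x_2,\ldots,x_{\ell-3}$ generate a profinitely dense subgroup.
\item\label{it:on} If $m \in I_\cS$, then $x_1,\ldots,x_{\ell-3}$ generate $\SL_{10}(\Z)$.
\item\label{it:off} If $m \notin I_\cS$, then $x_1,\ldots,x_\ell,y$ is a basis of a free group $E$, and $\phi(\gamma u) \geq 1$ for all $\gamma \in E \setminus \langle y \rangle$.
\item\label{it:asym} For no prime $p$ do the images of $x_2,\ldots,x_{\ell-1}$ in $\PSL_{10}(\F_p)$ lie in a single orbit of its automorphism group.
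\end{enumerate}
\end{proposition}
\begin{proof}
The matrix $y_0 = \exp(2e_1 \otimes e_3^* + e_3 \otimes e_2^*)$ is integral, fixes $u$ and $\phi$, and satisfies $j^{-2}y_0^j \to u \otimes \phi$ as $|j| \to \infty$. By a change of basis, for all non-zero integral $v$ and $\psi$ with $\psi(v) = 0$ there is a $y_{v,\psi} \in \SL_{10}(\Z)$ such that $j^{-2}y_{v,\psi}^j$ tends to a positive multiple of $v \otimes \psi$.

Call $s$ \emph{positive} if $\phi(su) > 0$ and $\phi(s^{-1}u) > 0$. Let $g$ be an elementary matrix. It has no negative eigenvalue, so we can choose an integral vector $v$ outside the span of $u$ and $g^{-1}u$ with $\phi(v),\phi(gv) > 0$. Then we can choose an integral form $\psi$ with $\psi(v) = 0$ and $\psi(u),\psi(g^{-1}u) > 0$. For large $j$, both $s = y_{v,\psi}^j$ and $gs$ are positive. Hence $\SL_{10}(\Z)$ is generated by finitely many positive elements $s_i$.

Apply Lemma~\ref{lem:pingpong} with $V = \R^{10}$, $\kappa = 2$ and $\cA = (D \setminus \{1\}) \cup \{s_i^{\pm1}\}$ to obtain $y$. Choose elements $t_i$ as in Lemma~\ref{lem:dense}. Append at least three more elements $y^{\alpha}s_1y^{-\beta}$ with new exponents, in such a way that the list consisting of $h_my$, a basis of $L$ and all the $t_i$ has prime length $\ell\geq 5$. Let $M$ be the largest exponent used, and let $x_1,\ldots,x_\ell$ be obtained from this list by the conjugation $\gamma \mapsto s_1y^{M+1}\gamma y^{-M-1}s_1^{-1}$. Then \ref{it:dense} holds, and \ref{it:on} follows as in the proof of Theorem~\ref{thm:dichotomy}.

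Let $m \notin I_\cS$. By Lemma~\ref{lem:normalform}, every non-empty reduced word in the $x_i$ equals an alternating word that begins with $s_1$ and ends with $s_1^{-1}$. So every reduced word in the $x_i$ and $y$ that involves some $x_i$ equals an alternating word with a letter from $\cA$. Now \ref{it:off} follows from Lemma~\ref{lem:pingpong} and integrality.

Properties \ref{it:dense}--\ref{it:off} persist if we multiply $x_{\ell-2}$ and $x_{\ell-1}$ by elements of the group $\langle x_2,\ldots,x_{\ell-3} \rangle$. By \ref{it:dense}, this allows us to prescribe their residues modulo any integer. Put $\chi(x) = \tr(x)\tr(x^{-1})$. This function is not constant on $\SL_{10}(\F_3)$, so we can arrange that $q = \chi(x_{\ell-2}) - \chi(x_2) \neq 0$. After that we arrange $x_{\ell-1} \equiv 1 \bmod q$. The automorphisms of $\PSL_{10}(\F_p)$ are generated by conjugations with $\GL_{10}(\F_p)$ and the inverse transpose, so they preserve $\chi$. This proves \ref{it:asym} for $p \nmid q$. If $p \mid q$, then the image of $x_{\ell-1}$ is trivial, while by \ref{it:dense} some other image is not.
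\end{proof}

\subsection{The pair}
Put $N = 10\ell + 5$ and write $\Z^N = V_1 \oplus \dots \oplus V_\ell \oplus V_0$, where $V_1,\ldots,V_\ell$ are copies of $\Z^{10}$ and $V_0 = \Z^5$. Let $\omega$ be the negative of the cyclic shift of the coordinates of $V_0$, extended by the identity on the other summands. Let $v_0 \in V_0$ be the first basis vector and let $f_0 = (-2,3,-2,1,1) \in V_0^*$. Then
\begin{equation}\label{eq:extra}
f_0(v_0) = -2 \quad\text{ and }\quad |f_0(\omega^jv_0)| \leq 3 \ \text{ for all } j.
\end{equation}
The vectors $\omega^jv_0$ span $V_0$. The forms $f_0\omega^j$ span $V_0^*$, because up to a shift the entries of $f_0$ are the coefficients of $(t + t^{-1} - 1)^2$, and
\[
(t + t^{-1} - 1)(t^2 + t^{-2} - 1) = 1 \quad\text{ in } \Z[t]/(t^5-1).
\]

We write $(\gamma_1,\ldots,\gamma_\ell)$ for the block diagonal matrix that acts by $\gamma_i$ on $V_i$ and trivially on $V_0$. Put $g_i = x_ix_{i+1} \cdots x_\ell$ and define
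\begin{gather*}
a(\xi_1,\ldots,\xi_\ell,\xi_0) = (\xi_2,\ldots,\xi_\ell,y\xi_1,\xi_0), \qquad g = (g_1,\ldots,g_\ell)\,\omega,\\
\mathbf{v} = (u,\ldots,u,v_0), \qquad \mathbf{f} = (\phi,\ldots,\phi,f_0), \qquad z = 1 + \mathbf{v} \otimes \mathbf{f}, \qquad b_m = gz.
\end{gather*}
Since $\mathbf{f}(\mathbf{v}) = -2$, the matrix $z$ is a reflection. It commutes with $a$, because $a$ fixes $\mathbf{v}$ and $\mathbf{f}$. We have $\det g = \det z = -1$, and so $a,b_m \in \SL_N(\Z)$. Note also that $a^\ell = (y,\ldots,y)$ and
\begin{equation}\label{eq:rotation}
a(\gamma_1,\ldots,\gamma_\ell)a^{-1} = (\gamma_2,\ldots,\gamma_\ell,y\gamma_1y^{-1}).
\end{equation}

\begin{lemma}\label{lem:pair-free}
If $m \notin I_\cS$, then $a$ and $b_m$ freely generate a free group.
\end{lemma}
\begin{proof}
Consider the abstract free group on $a$ and $g$, and its homomorphism to $\Z/\ell$ with $a \mapsto 1$ and $g \mapsto 0$. Elements outside the kernel permute $V_1,\ldots,V_\ell$ non-trivially. The kernel has the basis $a^\ell$, $a^{i-1}ga^{1-i}$ for $1 \leq i \leq \ell$. These elements act on $V_1$ as $y,g_1,\ldots,g_\ell$, which form a basis of $E$ by \ref{it:off}. Hence the matrix group $G = \langle a,g \rangle$ is free on $a$ and $g$, and restriction to $V_1$ maps the stabilizer $G_1$ of $V_1$ isomorphically onto $E$.

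An element $d \in G$ has exactly $\ell$ non-zero blocks on $V_1 \oplus \dots \oplus V_\ell$. Up to multiplication by powers of $y$ on both sides, each of them is the restriction to $V_1$ of an element $a^ida^j \in G_1$. If $d \notin \langle a \rangle$, then all these blocks therefore lie in $E \setminus \langle y \rangle$. By \ref{it:off} and \eqref{eq:extra},
\[
\mathbf{f}(d\mathbf{v}) \geq \ell - 3 \geq 2 \quad\text{ for all } d \in G \setminus \langle a \rangle.
\]
So the pairs $(v_i,f_i) = (d\mathbf{v},\mathbf{f}d^{-1})$, indexed by the cosets $i = d\langle a \rangle \in G/\langle a \rangle$, satisfy the assumptions of Lemma~\ref{lem:reflections}. The group $\cW$ generated by the corresponding reflections is normalized by $G$.

We claim that $\cW \cap G = 1$. Otherwise some $d \in G$ equals a product $r_{i_k} \cdots r_{i_1}$ as in Lemma~\ref{lem:reflections}. For every coset $j \notin \{i_1,\ldots,i_k\}$ the lemma applies to $x = v_j$ and gives $f_{i_k}(v_{dj}) < 0$. This means that $dj = i_k$ for infinitely many $j$, which is absurd.

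Thus there is a retraction $\cW \rtimes G \to G$. It sends $a$ and $b_m$ to the free generators $a$ and $g$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:pair-generates}
Let $R = \Z/q$ with $q \geq 2$, or let $R = \Z$ and $m \in I_\cS$. Then the images of $a$ and $b_m$ generate $\SL_N(R)$.
\end{lemma}
\begin{proof}
We work over $R$ and denote the group generated by $a$ and $b_m$ by $\Gamma$. As $z$ commutes with $a$, equation \eqref{eq:rotation} shows that $\Gamma$ contains
\[
c = b_mab_m^{-1}a^{-1} = gag^{-1}a^{-1} = (x_1,\ldots,x_{\ell-1},\ast).
\]
Let $T \leq \SL_{10}(R)^\ell$ be generated by the conjugates of $c$ under $\langle a \rangle$. By \ref{it:dense} or \ref{it:on}, the group $T$ projects onto the first factor, and by \eqref{eq:rotation} onto every factor.

We show that $T = \SL_{10}(R)^\ell$. A subgroup of a finite product of perfect groups that projects onto each pair of factors is the whole product \cite[Lemma 5.2.2]{Ribet}. Suppose then that $T$ does not project onto the product of the factors $i \neq j$. By Goursat's lemma, the two projections induce the same map onto some non-trivial group, and hence onto a simple group. The maximal normal subgroups of $\SL_{10}(R)$ are the kernels of the natural maps onto the groups $\PSL_{10}(\F_p)$; see \cite{BMS}. So for some prime $p$ we have $M_i = M_j$, where $M_k$ is the kernel of the map $T \to \PSL_{10}(\F_p)$ given by the $k$-th factor. Conjugation by $a$ permutes the $M_k$ cyclically, and $\ell$ is prime. Hence all $M_k$ coincide, and the $\ell$ maps differ by automorphisms of $\PSL_{10}(\F_p)$. Evaluating them at $c$ contradicts \ref{it:asym}.

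It follows that $\omega z = (g_1,\ldots,g_\ell)^{-1}b_m \in \Gamma$. Since $\omega$ centralizes $T$, we also obtain $zTz = (\omega z)^{-1}T(\omega z) \leq \Gamma$.

Let $v$ be the basis vector $e_3$ of $V_1$, and let $f$ be the corresponding coordinate form. Both are fixed by $z$ and by $\omega$. Consider the submodule
\[
W = \{w \in \ker f \mid 1 + w \otimes f \in \Gamma\}.
\]
It is invariant under all elements of $\Gamma$ that fix $f$, and it contains $V_1 \cap \ker f$. For the basis vector $e_2 \in V_1$ we have $z(1 + e_2 \otimes f)z = 1 + (e_2 + \mathbf{v}) \otimes f$. Hence $\mathbf{v} \in W$. So $W$ is invariant under $z$, and therefore under $\omega$. For $2 \leq j \leq \ell$, apply to $\mathbf{v}$ an element of the $j$-th factor of $T$ that sends $e_1$ to $e_1 + e_2$. This shows that $W$ contains $e_2 \in V_j$, and thus all of $V_j$. Now $\mathbf{v} \in W$ implies $v_0 \in W$, and $\omega$-invariance gives $V_0 \subseteq W$. We conclude that $W = \ker f$.

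The dual argument uses $z(1 + v \otimes e_1^*)z = 1 + v \otimes (e_1^* + \mathbf{f})$ and the fact that the forms $f_0\omega^j$ span $V_0^*$. It shows that $1 + v \otimes \psi \in \Gamma$ for all forms $\psi$ with $\psi(v) = 0$. So $\Gamma$ contains all elementary matrices in one row and in the corresponding column. Their commutators give the remaining elementary matrices, and these generate $\SL_N(R)$.
\end{proof}

\begin{theorem}\label{thm:two}
The sequence $(b_m)$ is computable, and every group $\langle a,b_m \rangle$ is profinitely dense in $\SL_N(\Z)$. It equals $\SL_N(\Z)$ if $m$ belongs to the undecidable set $I_\cS$, and it is free of rank $2$ otherwise.
\end{theorem}
\begin{proof}
The matrix $b_m$ depends on $m$ only through $x_1$, which is computable. Profinite density follows from Lemma~\ref{lem:pair-generates} and the congruence subgroup property. The two cases are Lemma~\ref{lem:pair-generates} for $R = \Z$ and Lemma~\ref{lem:pair-free}.
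\end{proof}

\section{Questions}\label{sec:questions}
Our results say nothing about the smallest dimensions. For $n = 4$ and $n = 5$ the membership problem is unsolvable, but we do not know how to meet the positivity condition \ref{it:large}.

\begin{question}
Is thinness decidable for subgroups of $\SL_n(\Z)$ when $n \in \{3,4,5\}$? Is the freeness problem solvable in $\SL_n(\Z)$ when $3 \leq n \leq 9$?
\end{question}

The number $N$ in Theorem~\ref{thm:two-intro} is large, since it grows with the common denominator of a FRACTRAN program. The pairs that arise in practice are also much more special than ours.

\begin{question}
Is thinness decidable for pairs $a,b \in \GL_n(\Z)$ such that $a^{-1}b - 1$ has rank one, and in particular for hypergeometric monodromy groups?
\end{question}

Finally, the signs of real numbers are used both in \ref{it:large} and in Lemma~\ref{lem:reflections}.

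\begin{question}
Does Theorem~\ref{thm:thin-intro} hold for $\SL_n(\F_p[t])$ when $n$ is large?
\end{question}

\end{document}
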